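\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Contour Lines of the Discrete Gaussian Free Field:\\ The Full Scaling Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the collection of all contour lines of the discrete Gaussian free field on the triangular lattice, at any fixed height, converges to a conformally invariant process of continuum loops, obtained by iterating first passage sets of the continuum field. The sign clusters and the measures they carry converge as well, as conjectured by Aru, Lupu and Sep\'ulveda.
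\end{abstract}

\section{Introduction and Main Results}\label{intro}

A rough two-dimensional surface in equilibrium is expected to look, on large scales, like a Gaussian free field (GFF). Cutting the surface at a fixed height gives a strongly dependent percolation model, whose cluster boundaries are the contour lines of the surface. Because the GFF is conformally invariant, physicists predicted that these lines form a conformally invariant gas of loops (see, e.g.,~\cite{KH}). This does not follow from convergence of the heights. The limiting field is only a distribution, and contour lines are sensitive to microscopic changes of the surface.

The basic lattice example is the discrete GFF. For this model, Schramm and Sheffield~\cite{SS1,SS2} proved that a single contour line, forced between two boundary points by the boundary conditions, converges to $SLE_4$. The heights on its two sides average to $\pm\lambda$, where $\lambda=\sqrt{\pi/8}$. A detailed continuum theory has since been built on this coupling. It includes the coupling with the conformal loop ensemble $CLE_4$ found by Miller and Sheffield (see~\cite{ASW}), two-valued sets~\cite{ASW} and first passage sets~\cite{ALS1}.

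One interface does not by itself describe all cluster boundaries. For critical percolation, Camia and Newman~\cite{CN} showed how to pass from the first to the second. Full scaling limits were later obtained for Ising and FK-Ising loops~\cite{BH,KS} and double random currents~\cite{DLQ}, and recently for double dimers and Ashkin--Teller currents~\cite{OA1,OA2}. For the free field, such results are available on the \emph{metric graph}~\cite{Lu2,ALS2,ALS3}. There the field is interpolated by Brownian bridges and vanishes on the boundary of each cluster, and the clusters have an exact loop soup representation~\cite{Lu1}.

The sign clusters of the discrete field itself are macroscopically different and have no such representation. There are estimates on crossings and arm events for them~\cite{DL,DWW,BGL,FX}, but to our knowledge even the existence of their scaling limit has remained open. Aru, Lupu and Sep\'ulveda~\cite[Section~6]{ALS3} conjectured a description of that limit. Here we prove that the limit exists at every height, and we confirm their description. We work on the triangular lattice with constant boundary values.

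The strategy comes from~\cite{CN}. One imposes fictitious boundary conditions, so that pieces of loops become pieces of a chordal interface whose limit is known. One then shows that the discrete domains cut out by these curves converge to the continuum ones, and iterates. Two features of the free field prevent a direct transcription. An explored boundary carries random, unbounded heights, to which the chordal theorem does not apply. Also, in the limit a loop does not touch the loop surrounding it, so it cannot be reached from there by a chordal exploration.

We therefore produce the fictitious boundary conditions by adding to the field a function of bounded Dirichlet energy. The function vanishes near the piece of contour of interest and steers the chordal interface onto it. Such shifts are a familiar tool in the continuum~\cite{SS2,MS}. We show that a fixed countable family of them captures every macroscopic contour on the lattice. This replaces the six-arm bound of~\cite{CN}, and a martingale inequality replaces the three-arm bound at the boundary.

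Section~\ref{quick} states the results, and Section~\ref{defs} collects definitions and known facts. The continuum and discrete constructions are given in Sections~\ref{construct} and~\ref{lattice}. Section~\ref{technical} contains the chordal theorem, which we call statement~(S), and our technical results. All proofs are in Section~\ref{proofs}.

\subsection{Main Results}\label{quick}

Let $D$ be a bounded Jordan domain, and let $D_n\subset D$ be approximations of $D$ on triangular lattices of mesh $\delta_n\to0$. Let $\phi_n$ be the zero-boundary discrete GFF in $D_n$. We take any coupling in which $\phi_n$ converges in probability to a zero-boundary GFF $\Phi$ in $D$. For $a\ge0$, let $\Gamma^a_n$ be the collection of loops separating the vertices where $\phi_n<-a$ from the others. Positive heights are covered by changing the sign of the field.

\begin{theorem}\label{exist}
For every $a\ge0$, $\Gamma^a_n$ converges in probability to a collection $\Gamma^a$ of continuous loops which is a measurable function of $\Phi$. In particular, the convergence holds jointly for any finite set of heights.
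\end{theorem}

The topology, defined in Section~\ref{space}, matches macroscopic loops one to one and compares them as curves. We say that a loop has {\bf generation} $k$ if exactly $k-1$ other loops surround it.

\begin{theorem}\label{features}
The process $\Gamma^a$ has the following properties.
\begin{enumerate}
\item Almost surely, for each $\eps>0$ only finitely many loops have diameter larger than $\eps$. No point of $D$ is visited twice, either by one loop or by two. Only loops of generation one can touch $\partial D$.
\item A conformal map from $D$ onto a bounded Jordan domain $D'$ sends $\Gamma^a$ to a process with the law of $\Gamma^a$ in $D'$.
\item A fixed $z\in D$ is almost surely surrounded by one loop of each generation. Let $r_k$ be the conformal radius from $z$ of the $k$th loop, and $r_0$ that of $D$. The variables $\log(r_{k-1}/r_k)$ are independent. They are distributed as $2\pi(a+\lambda)^2/Z^2$ for $k=1$ and as $\pi^2/Z^2$ for $k\ge2$, where $Z$ is standard normal.
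\end{enumerate}
\end{theorem}

Each discrete loop is the outer boundary of a cluster. We give the cluster the measure with density $|\phi_n+a|$ on the hexagons dual to its vertices.

\begin{theorem}\label{identify}
The loops of $\Gamma^a$ are the boundaries of the holes in the iteration of first passage sets described in Section~\ref{construct}. Jointly with each loop, the cluster it bounds converges in the Hausdorff metric to the first passage set of depth $2\lambda$ in the corresponding hole. The measure on the cluster converges weakly to the Minkowski content measure of that set.
\end{theorem}

We give two consequences in terms of the two-valued sets $\A_{-b,b}$ of Section~\ref{local}. The first is the description conjectured in~\cite{ALS3}.

\begin{corollary}\label{conj}
The sign clusters of $\phi_n$, with their signs, outer boundaries and measures, converge in probability to those given by the following recursion. Start from the holes of $\A_{-\lambda,\lambda}$, which have labels $\pm\lambda$. In a hole with label $\sigma\lambda$, the first passage set of depth $2\lambda$ of $\sigma\Phi-\lambda$ is a cluster of sign $\sigma$. Give its holes the label $-\sigma\lambda$, and repeat.
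\end{corollary}

\begin{corollary}\label{cle}
For $a>0$, the outermost loops among the contours of $\phi_n$ at heights $a$ and $-a$ converge in probability to the loops of $\A_{-a-\lambda,a+\lambda}$. For $a=\lambda$ the limit is $CLE_4$.
\end{corollary}

The loops at a single height are much more sparsely nested than those of percolation. By Theorem~\ref{features}, the number of loops around $z$ with conformal radius larger than $r$, divided by $\sqrt{\log(1/r)}$, converges in law to $|Z|/\pi$ as $r\to0$. For percolation this number is of order $\log(1/r)$.

\section{Preliminary Definitions and Results}\label{defs}

We write $\mathbb D$ for the unit disc, $\mathbb H$ for the upper half-plane and $B(z,r)$ for an open disc. A disc is {\bf rational} if its center and radius are. Positive constants $c,C$ may change from line to line and never depend on $n$.

\subsection{The Space of Loops}\label{space}

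The distance between two curves or two loops is the uniform distance, minimized over parametrizations. Two collections of loops are within distance $\eps$ if there is a partial bijection between them such that matched loops are within distance $\eps$ and unmatched loops have diameter at most $\eps$. When loops carry clusters and measures, we also ask that matched clusters and measures be within $\eps$ in the Hausdorff and Prohorov metrics.

We use the compactness criterion of~\cite{AB}. A family of curves in a bounded set is precompact if, for each $w>0$, the number of disjoint subarcs of diameter at least $w$ is bounded over the family.

\subsection{Local Sets and First Passage Sets}\label{local}

The zero-boundary GFF $\Phi$ in a bounded simply connected domain $O$ has covariance $(-\Delta)^{-1}$. A random closed set $A\subset\overline O$ is {\bf local} if there is a random distribution $\Phi_A$, harmonic off $A$, such that given $(A,\Phi_A)$ the field $\Phi-\Phi_A$ is a zero-boundary GFF in $O\setminus A$. The components of $O\setminus A$ are the {\bf holes} of $A$. We need three facts from~\cite{ASW,ALS1}; see also~\cite[Section~2]{ALS3}.

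\begin{itemize}
\item[(F1)] For $b>0$ there is a connected local set $A\supset\partial O$ such that $\Phi_A=-b$ off $A$ and $\Phi_A+b$ is a positive measure. It is a measurable function of $\Phi$, and any local set with these properties equals it almost surely \cite[Theorem~4.3]{ALS1}. It is called the {\bf first passage set} of depth $b$, written $\A_{-b}(\Phi)$, and it commutes with conformal maps.
\item[(F2)] For this set, $\Phi_A+b$ is the Minkowski content measure
\[
\lim_{r\to0}\tfrac12|\log r|^{1/2}\,1_{\{\dist(z,A)\le r\}}\,dz
\]
in $O$ \cite[Theorem~5.1]{ALS1}. For fixed $z$, the logarithm of the ratio of the conformal radii of $O$ and $O\setminus A$ from $z$ is distributed as $2\pi$ times the hitting time of $-b$ by standard Brownian motion.
\item[(F3)] For $b\ge\lambda$, the {\bf two-valued set} $\A_{-b,b}$ is a local set, determined by $\Phi$, for which $\Phi_A$ is a function equal to $b$ or $-b$ on each hole. This value is the label of the hole. The hole boundaries of $\A_{-2\lambda,2\lambda}$ form a $CLE_4$.
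\end{itemize}

Add to $\A_{-b,b}$ the set $\A_{-2b}(\Phi-b)$ in each hole labeled $b$. The result is a local set with the properties in (F1). Hence:
\begin{itemize}
\item[(F4)] The holes of $\A_{-b}$ are the holes of $\A_{-b,b}$ labeled $-b$, together with the holes of $\A_{-2b}(\Phi-b)$ inside those labeled $b$.
\end{itemize}

\subsection{Random Walks and Conformal Maps}

We use standard discrete potential theory~\cite{CS,LL}. This includes convergence of Green functions, harmonic measures and capacities, gradient bounds for harmonic functions, and the mean value inequality for nonnegative subharmonic functions. The {\bf Beurling estimate} says that, for some $\beta>0$, if a lattice path crosses an annulus of radii $\delta_n\le r<R$, then simple random walk crosses the annulus without hitting the path with probability at most $C(r/R)^\beta$.

We also use Rad\'o's theorem~\cite[Theorem~2.11]{Po}: when Jordan curves converge uniformly to a Jordan curve, the normalized conformal maps from $\mathbb D$ onto their interiors converge uniformly on $\overline{\mathbb D}$.

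\section{Construction of the Continuum Contour Loops}\label{construct}

Fix $a\ge0$ and put $h=a+\Phi$. Let $A^0=\partial D$ and $A^1=\A_{-a-\lambda}(\Phi)$. In each hole of $A^1$, the field $h$ is a GFF with boundary value $-\lambda$.

Suppose that $A^k$ has been defined for some $k\ge1$, and that $h$ has boundary value $(-1)^k\lambda$ in its holes. In each hole $O$, the field $(-1)^kh-\lambda$ is a zero-boundary GFF. Let $C_O$ be its first passage set of depth $2\lambda$, and put
\[
A^{k+1}=A^k\cup\bigcup_O C_O .
\]
In the holes of $A^{k+1}$, the field $h$ has boundary value $(-1)^{k+1}\lambda$, so the construction can be continued.

The loops of generation $k$ in $\Gamma^a$ are the boundaries of the holes of $A^k$, each parametrized by a conformal map from $\mathbb D$ onto the hole. The proof of Theorem~\ref{identify} shows in particular that these maps extend continuously to $\overline{\mathbb D}$. By (F1), the whole construction is a measurable function of $\Phi$.

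\section{Lattices and Paths}\label{lattice}

The domain $D_n\subset D$ is bounded by a simple closed path of the triangular lattice of mesh $\delta_n$. We assume that $\partial D_n\to\partial D$ uniformly, for parametrizations which we fix. A point $x$ or an arc $I$ of $\partial D$ then corresponds to a point $x_n$ or an arc $I_n$ of $\partial D_n$.

Let $V_n$ and $\partial_n$ be the sets of interior and boundary vertices, and put
\[
\En(f,g)=3^{-1/2}\sum_{\{u,v\}}(f(u)-f(v))(g(u)-g(v)),
\]
where the sum is over edges in $\overline{D_n}$. The field $\phi_n$ vanishes off $V_n$ and has density proportional to $e^{-\En(\phi,\phi)/2}$. We write $G_U$ for the covariance of the analogous field on $U\subset V_n$. Lattice functions are regarded as constant on dual hexagons, and fields converge in the Sobolev space $H^{-2}(\mathbb C)$.

Put $h_n=a+\phi_n$. An interior vertex is {\bf positive} or {\bf negative} according to the sign of $h_n$, and boundary vertices count as positive. The {\bf contours}, which make up $\Gamma_n^a$, are the disjoint simple loops of the hexagonal lattice that separate the two signs. The vertices {\bf along} a dual path are the endpoints of the edges it crosses. Those on either side form a lattice path.

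\subsection{Explorations}\label{explo}

A random set $S\subset V_n$ is a {\bf stopping set} if each event $\{S=s\}$ depends only on the field on $s$. Let $\mathcal F_S$ be generated by $S$ and the field on $S$. Let $H^Sf$ be equal to $f$ on $S\cup\partial_n$ and harmonic elsewhere. Given $\mathcal F_S$, the field $h_n-H^Sh_n$ is a zero-boundary field on $V_n\setminus S$.

We use a standard passage to the limit (see \cite{SS2} and \cite[Section~4]{ALS2}).
\begin{itemize}
\item[(L)] Let $S_n$ be stopping sets with $S_n\cup\partial_n$ connected. Then $(\phi_n,S_n\cup\partial_n,H^{S_n}\phi_n)$ is tight, and every subsequential limit $(\Phi,A,\Phi_A)$ is a local set. The conditional law of $\Phi-\Phi_A$ is unchanged if one also conditions on limits of $\mathcal F_{S_n}$-measurable variables. The convergence can be realized almost surely, with $H^{S_n}\phi_n\to\Phi_A$ locally uniformly in $D\setminus A$.
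\end{itemize}
Indeed, $H^{S_n}\phi_n$ is a conditional expectation of $\phi_n$, and the Green functions $G_{V_n\setminus S_n}$ converge because of the connectedness. At distance $r$ from $S_n\cup\partial_n$, the value of $H^{S_n}\phi_n$ is a conditional expectation of a circle average of variance at most $C(r)$. This gives the local uniform convergence.

For $M\ge a$, an {\bf $M$-exploration} is a deterministic adaptive procedure that asks questions of the form ``is $h_n(v)>t$?'' with $|t|\le M$. The queried vertices form a stopping set $S$. The {\bf outcome} is an event
\[
\K=\{l_v<h_n(v)<r_v\text{ for all }v\in S\}.
\]
We condition only on outcomes of positive probability. Let $S_+$ and $S_-$ be the sets of $v\in S$ for which $(l_v,r_v)$ is $(0,\infty)$ and $(-\infty,0)$ respectively.

A vertex is {\bf capped} if it is in $\partial_n$, or in $S$ with $r_v<\infty$. It is {\bf floored} if it is in $\partial_n$, or in $S$ with $l_v>-\infty$. The exploration is {\bf balanced} if every vertex of $S$ is within one step of a capped vertex and within one step of a floored vertex. An exploration that only follows interfaces is balanced.

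\subsection{Boundary Excursions}

Let $I\subset\partial_n$. For each edge from $I$ to $V_n$, give mass $3^{-1/2}$ to the random walk that starts with this edge and stops on returning to $\partial_n$. This defines the measure of {\bf excursions from $I$}. Let $\mu_{I,S}(v)$ be the mass of those whose first visit to $S$ is at $v$. Let $u_I(v)$ be the probability that a walk from $v\in V_n$ first hits $\partial_n$ in $I$, and set $u_I=0$ on $\partial_n$.

If $Z\subset V_n$ is at distance $d$ from $I$, then
\begin{equation}\label{flux}
\capa(Z)\min_Zu_I\ \le\ \mu_{I,Z}(Z)\ \le\ C\Big(1+\frac{\min(\diam I,\diam Z)}{d}\Big)^2,
\end{equation}
where $\capa(Z)$ is the effective conductance between $Z$ and $\partial_n$. The lower bound follows by reversing time. For the upper bound, $\mu_{I,Z}(Z)$ is at most the effective conductance between $I$ and $Z$, which one bounds with a test function linear in the distance to the smaller set.

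\subsection{Tilted Interfaces}\label{tilts}

Two marked points $x,y\in\partial D$ divide $\partial D$ into open arcs $\partial_+$ and $\partial_-$. Let $b_n$ be discrete harmonic with values $\pm\lambda$ on the corresponding arcs of $\partial D_n$. A {\bf tilt} is a sequence of functions
\[
f_n=(1-\chi)(b_n-a)+\xi,\qquad \chi,\xi\in C_c^\infty(D),\quad 0\le\chi\le1 .
\]
The field
\begin{equation}\label{shift}
h_n+f_n=\phi_n+b_n+\big[\chi(a-b_n)+\xi\big]
\end{equation}
has boundary values $\pm\lambda$. Let $\gamma^f_n$ be its chordal sign interface, and let $S^f_n$ be the set of interior vertices along it. The interface divides $D_n$ into a $+$ side and a $-$ side. It is found by a balanced $M$-exploration, with $M$ independent of $n$.

A pair $(U_+,U_-)$ of connected finite unions of rational discs is {\bf admissible} if the closures are disjoint, both sets meet $\partial D$, and $\overline{U_\pm}\cap\partial D\subset\partial_\pm$.

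\subsection{Full Discrete Construction}\label{full}

A vertex has generation $k$ if exactly $k$ contours surround it. Its sign is then $(-1)^k$. Let $S^k_n$ consist of the interior vertices that have generation less than $k$ or are adjacent to a vertex of generation less than $k$. Thus $S^0_n=\emptyset$. The set $S_n^k$ is found by an exploration that starts from $\partial_n$ and reveals $k$ successive layers of clusters. We put $H^k_n=H^{S^k_n}h_n$, and we let $W^k_n$ be the set of interior vertices of generation at least $k$.

\section{Main Technical Results}\label{technical}

The only convergence theorem for interfaces that we use is the following. It is due to Schramm and Sheffield (\cite{SS1} and \cite[Section~1.4]{SS2}), and is transferred from $\mathbb H$ to $D$ by Rad\'o's theorem.
\begin{itemize}
\item[(S)] Let $\gamma_n$ be the chordal interface of $\phi_n+b_n$, and let $b=\lim b_n$. Then $(\phi_n,\gamma_n)$ converges in law to $(\Phi,\gamma)$, where $\gamma$ is an $SLE_4$ from $x$ to $y$. In particular, $\gamma$ is simple and meets $\partial D$ only at $x$ and $y$. Given $\gamma$, the field $\Phi+b$ is a GFF in $D\setminus\gamma$ with boundary value $\pm\lambda$ on the $\pm$ side.
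\end{itemize}

\subsection{Preliminary Results}

The first four lemmas do not use (S). The first is a variant of the expectation bounds in~\cite[Section~3]{SS1}. The second combines an exploration martingale with entropic repulsion, an idea from~\cite{DL,DWW}.

\begin{lemma}\label{moments}
Let $\K$ be an outcome of an $M$-exploration. The constants below depend only on $M$.
\begin{enumerate}
\item Let $W\subset V_n$. Suppose that all vertices outside $W$ adjacent to $W$ are capped, and that each vertex of $W\cap S$ is within one step of a capped vertex. Then $\E[(H^Sh_n(v)^+)^2\mid\K]\le C$ for $v\in W$. The same holds for negative parts, with ``floored'' in place of ``capped.''
\item If the exploration is balanced, then $|\E[h_n(v)\mid\K]|\le C$ for all $v$, and $\pm\E[h_n(v)\mid\K]\ge c$ for $v\in S_\pm$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{expo}
For a balanced $M$-exploration and a deterministic $I\subset\partial_n$,
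\[
\Prob\big(\mu_{I,S}(S_-)\ge N,\ \mu_{I,S}(S\setminus S_-)\le L\big)\le e^{CL-cN},
\]
where $c,C$ depend only on $M$. If $a=0$, the same holds with $S_+$ in place of $S_-$.
\end{lemma}

A {\bf one-signed path} is a path in $V_n$ on which $\phi_n$ has constant sign. Since $a\ge0$, the negative vertices along a contour form such a path.

\begin{lemma}\label{arm}
Fix $w>0$ and $x\in\partial D$. The probabilities of the following events tend to zero as $n\to\infty$ and then $\eps\to0$.
\begin{enumerate}
\item A one-signed path joins $B(x,\eps)$ to the complement of $B(x,w)$.
\item A one-signed path of diameter at least $w$ stays within distance $\eps$ of $\partial D$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{high}
Fix $w>0$ and a compact $K\subset D$. The probability that $\phi_n\le-M$ on some path of diameter at least $w$ starting in $K$ tends to zero as $n\to\infty$ and then $M\to\infty$.
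\end{lemma}

The next two lemmas describe tilted interfaces and show that they can be steered.

\begin{lemma}\label{tilted}
For every tilt, $\gamma^f_n$ is tight. Its subsequential limits are simple curves that meet $\partial D$ only at the marked points. For each $r>0$, the maximum of $|H^{S^f_n}(h_n+f_n)\mp\lambda|$, over vertices on the $\pm$ side at distance at least $r$ from $\gamma_n^f\cup\partial D_n$, tends to zero in probability.
\end{lemma}

\begin{lemma}\label{steer}
Let $(U_+,U_-)$ be admissible, let $K_\pm\subset U_\pm$ and $K\subset D$ be compact, and let $\eta>0$. There is a tilt such that:
\begin{enumerate}
\item $f_n\ge0$ on $K\setminus U_-$, and $f_n\le0$ on $K\setminus U_+$;
\item for large $n$, with probability at least $1-\eta$, the sets $K_\pm\cap D_n$ lie on the $\pm$ sides of $\gamma^f_n$.
\end{enumerate}
\end{lemma}

We say that the tilt {\bf succeeds} when the event in part~2 occurs.

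\begin{lemma}\label{tight}
For each $w>0$, the maximal number of disjoint arcs of contours with diameter at least $w$ is bounded in probability.
\end{lemma}

The last lemma says that the behavior of $H^Sh_n$ near $S$ is determined locally. It is a discrete counterpart of a property of local sets in~\cite[Section~3]{SS2}.

\begin{lemma}\label{compare}
Let $B_0=B(z,8r)$ have closure in $D$, and let $S$ be a stopping set with $S\cup\partial_n$ connected. Put $\Lambda^S=H^{S\cup(V_n\setminus B_0)}h_n-H^Sh_n$. For large $n$ there is a random variable $\Theta$ with $\E\Theta^2\le C(B_0)$ such that
\[
|\Lambda^S(v)|\le\Theta\,(\dist(v,S)/r)^\beta\qquad\text{for }v\in B(z,r).
\]
\end{lemma}

\subsection{Main Technical Theorems}\label{thms}

Fix a countable dense set $\mathcal P\subset\partial D$. For each pair of marked points in $\mathcal P$ and each admissible pair, take compact exhaustions $K^j_\pm$ of $U_\pm$ and $K^j$ of $D$. For each $j$, choose a tilt from Lemma~\ref{steer} with $\eta=2^{-j}$. These tilts form a countable family $\mathcal T$.

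List the contours $\ell^1_n,\ell^2_n,\dots$ by decreasing diameter, completing the list with constant loops. By Lemma~\ref{tight} and Section~\ref{space}, each $\ell^j_n$ is tight. So is its generation, which is at most $j$ up to ties in diameter.

By Skorokhod's theorem, every subsequence has a further subsequence along which we may assume that the following converge almost surely:
\begin{itemize}
\item the field $\phi_n$, the loops $\ell^j_n$ and their generations;
\item the sets $S^k_n\cup\partial_n$ and the functions $H^k_n$, in the sense of (L), with limits $\tilde A^k$ and $H^k$;
\item for each tilt in $\mathcal T$, the interface and the indicator of success;
\item countably many auxiliary variables, each tight or with values in $[0,\infty]$, namely those in Lemmas~\ref{tilted} and~\ref{compare} and those introduced in Section~\ref{proofs}.
\end{itemize}
A {\bf limit loop} is a nonconstant limit $\ell$ of some $\ell_n=\ell^j_n$. Only finitely many have diameter above a given size. We parametrize $\ell$ without intervals of constancy, and $\ell_n$ so that it converges uniformly.

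By Lemma~\ref{arm}, almost surely no arc of a limit loop is contained in $\partial D$, and a fixed point of $\partial D$ lies on no limit loop. By the Borel--Cantelli lemma, almost surely, for each admissible pair and all large $j$, the $j$th tilt succeeds for all large $n$.

The following three theorems hold almost surely in any such subsequential limit.

\begin{theorem}\label{bulk}
No point of $D$ is visited twice by the limit loops. Moreover, let $p\in D$ lie on a limit loop $\ell$, and choose any two marked points in $\mathcal P$. Then there are a tilt in $\mathcal T$ with these marked points and a disc $B\ni p$ such that, for large $n$,
\[
f_n=0\text{ on }B\qquad\text{and}\qquad\ell_n\cap B=\gamma^f_n\cap B .
\]
\end{theorem}

\begin{theorem}\label{boundary}
Limit loops of generation at least two do not touch $\partial D$. Moreover, let $\ell$ be a limit loop. Suppose that, along a subsequence, $c_n$ are crosscuts of the interior of $\ell_n$ with $\diam c_n\to0$. The endpoints of $c_n$ divide $\ell_n$ into two arcs, and the smaller of their diameters tends to zero.
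\end{theorem}

\begin{theorem}\label{layers}
For every $k\ge1$, the set $\tilde A^k$ is the set $A^k$ of Section~\ref{construct}, and $H^k=(-1)^k\lambda$ in its holes.
\end{theorem}

\section{Proofs}\label{proofs}

\pf{Lemma~\ref{moments}}
Write $\|\cdot\|$ for the $L^2$ norm given $\K$. Let $m<\infty$ be the larger of $M$ and $\max_{v\in W\cap S}\|h_n(v)^+\|$. A walk from $W$ first hits $S\cup\partial_n$ in $W\cap S$ or at a capped vertex. Hence $\|H^Sh_n(u)^+\|\le m$ for $u\in W$.

Let $v\in W\cap S$. A neighbor $u\notin S\cup\partial_n$ of $v$ belongs to $W$. The variable $h_n(u)-H^Sh_n(u)$ is centered Gaussian, with variance at most the resistance $\sqrt3$ of one edge. It follows that every neighbor $u$ of $v$ satisfies $\|h_n(u)^+\|\le m+C$.

Suppose that $v$ is not capped. Given $\K$ and all other values, $h_n(v)$ is a Gaussian of fixed variance conditioned to exceed $l_v\le M$. Its unconditioned mean is the average $\bar h$ over the six neighbors. So $h_n(v)$ is stochastically dominated by $M+\bar h^++C|Z|$. One neighbor is capped, and therefore
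\[
\|h_n(v)^+\|\le M+C+\tfrac16M+\tfrac56(m+C).
\]
This also holds if $v$ is capped. Maximizing over $v$ gives $m\le C(M)$. Negative parts are treated in the same way, which proves part~1.

For a balanced exploration, apply part~1 with $W=V_n$ to both signs. This bounds $\E[h_n(v)\mid\K]=\E[H^Sh_n(v)\mid\K]$. The argument also gives $\|\bar h\|\le C$ at each $v\in S$, so $|\bar h|\le2C$ with conditional probability at least $3/4$. If $v\in S_+$, then on that event the mean of $h_n(v)$ given $\K$ and all other values is bounded below. The case $v\in S_-$ is symmetric.\epf

\pf{Lemma~\ref{expo}}
Write $u=u_I$ and $\mu=\mu_{I,S}$. If $g$ vanishes on $\partial_n$, summation by parts shows that $\En(u,g)$ is $3^{-1/2}$ times the sum of $g$ over the interior endpoints of the edges leaving $I$. Therefore
\[
\En(u,H^S\phi_n)=\sum_{v\in S}\mu(v)\phi_n(v),\qquad
\En(H^Su,H^Su)=\En(u,H^Su)\le\mu(S).
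\]
For $\theta>0$, the variable $\exp(-\theta\En(u,\phi_n)-\theta^2\En(u,u)/2)$ has mean one. Its conditional expectation given $\mathcal F_S$ is
\[
\exp\big(-\theta\En(u,H^S\phi_n)-\theta^2\En(H^Su,H^Su)/2\big).
\]
Jensen's inequality given $\K$ now yields
\[
\E\exp\Big(-\theta\sum_{v\in S}\mu(v)\,\E[\phi_n(v)\mid\K]-\frac{\theta^2}2\mu(S)\Big)\le1 .
\]
Since $\phi_n\le h_n$, Lemma~\ref{moments} gives $\E[\phi_n(v)\mid\K]\le-c$ on $S_-$ and $\E[\phi_n(v)\mid\K]\le C$ elsewhere. Take $\theta=c$ and apply Markov's inequality. For $a=0$ the two signs are symmetric.\epf

\pf{Lemma~\ref{arm}}
The statement concerns $\phi_n$ only, so we take $a=0$. By Rad\'o's theorem there are conformal maps $\psi_n:\mathbb H\to D_n$ converging uniformly to $\psi:\mathbb H\to D$, with $\psi(0)=x$. We name subsets of $\overline{D_n}$ by their preimages under $\psi_n$.

Fix an integer $m$. Choose $t$ so that $\psi(\{|z|\le t\})\subset B(x,w/2)$. For $0<s<2^{-m}t$, put
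\[
I^1=(s,2^ms),\qquad I^2=(2^{-m}s,s),\qquad J^i=-I^i .
\]
Take first $s$ and then $r<2^{-m}s$ small. By the upper bound in~(\ref{flux}), we can arrange that for large $n$ the following two masses are at most an absolute constant $C$:
\begin{itemize}
\item that of excursions from $I^1$ coming within $2\delta_n$ of the crosscut $\{|z|=t\}$;
\item that of excursions from $I^2$ coming within $2\delta_n$ of the crosscut $\{|z|=r\}$.
\end{itemize}
On the other hand, the excursions from $I^i$ that end in $J^i$ have mass at least $cm$ for large $n$. To see this, split $I^i$ into $m$ intervals $(\rho,2\rho)$. Consider the excursions from such an interval that visit $\{|z-i\rho|\le\rho/2\}$ and end in $(-2\rho,-\rho)$. By~(\ref{flux}), their mass is at least the product of a capacity and two harmonic measures. These have positive limits, independent of $\rho$ by conformal invariance.

Give the boundary the fictitious signs $+$ on $(-s,\infty)$ and $-$ on $(-\infty,-s)$. Follow the interface from $-s$. Stop when it leaves $\{r<|z|<t\}$ or enters a triangle with a vertex in $I^1\cup I^2$. This exploration is balanced.

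Suppose that it stops on $\{|z|=r\}$. Continue the interface along this semicircle to $-r$. The resulting crosscut has $J^2$ on its positive side and $I^2$ on its negative side. An excursion from $I^2$ that stays away from the semicircle can reach $J^2$ or $S_+$ only after visiting $S_-$. Hence
\[
\mu_{I^2,S}(S_-)\ge cm-C,\qquad\mu_{I^2,S}(S\setminus S_-)\le C .
\]
If the interface stops on $\{|z|=t\}$, continue it along that semicircle to $-t$. We get the same inequalities for $I^1$ and $S_+$. By Lemma~\ref{expo}, these two cases have total probability at most $Ce^{-cm}$.

In the remaining case, join the tip to the vertex in $I^1\cup I^2$. We obtain a crosscut that no one-signed path can cross. For small $\eps$ and large $n$, it separates $B(x,\eps)$ from the complement of $B(x,w)$ in $D_n$. Since $m$ is arbitrary, part~1 follows.

For part~2, take a finite set $F\subset\partial D$ meeting every arc of diameter at least $w$. As $\eps\to0$, Hausdorff limits of the paths in question are continua in $\partial D$ of diameter at least $w$. So for any $\eps'>0$, if $\eps$ is small, each such path comes within $\eps'$ of $F$. Apply part~1 at the points of $F$, with $w/3$ in place of $w$.\epf

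\pf{Lemma~\ref{high}}
This is a known application of the isomorphism theorem (compare~\cite{DWW,BGL}). By~\cite[Propositions~2.4 and~2.5]{ALS2}, which build on~\cite{Lu1}, we can couple $\phi_n$ with a Poisson process of excursions from $\partial_n$, of intensity $M^2/2$ times the excursion measure, so that $\phi_n>-M$ at every visited vertex.

Cover $K$ by finitely many discs $B(z,r)$ with $5r<w$ and $B(z,3r)\subset D$. The excursions containing a circuit around $z$ in $B(z,2r)\setminus B(z,r)$ have mass bounded below. So all these circuits are present with probability at least $1-Ce^{-cM^2}$. A path as in the statement must share a vertex with one of them.\epf

\pf{Lemma~\ref{tilted}}
First let $\chi=\xi=0$. The assertions on the curve are part of (S). Take a subsequential limit $(\Phi,\gamma,\Phi_\gamma)$ as in (L). By (L) and (S), a test integral of $\Phi$ has the same conditional variance given $(\gamma,\Phi_\gamma)$ as given $\gamma$. Hence $\Phi_\gamma=\E[\Phi\mid\gamma]$, which means that $\Phi_\gamma+b=\pm\lambda$ on the two sides. The last assertion now follows from (L).

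In general, the bracket in~(\ref{shift}) vanishes on $\partial_n$ and has bounded energy, because $b_n$ is uniformly Lipschitz on compact sets. So the law of $h_n+f_n$ has a density with bounded second moment with respect to that of $\phi_n+b_n$. An event of probability $q$ for the second field thus has probability at most $C\sqrt q$ for the first. This transfers tightness and convergence in probability. It also shows that subsequential limits of $\gamma^f_n$ are absolutely continuous with respect to $SLE_4$.\epf

\pf{Lemma~\ref{steer}}
Enlarge $K_\pm$ so that they are path-connected and their interiors meet $\partial D$. Choose $w$ so that their closed $2w$-neighborhoods $N_\pm$ lie in $U_\pm$. By Lemmas~\ref{arm} and~\ref{high}, there are $\eps<w$ and $M>a$ such that, for large $n$, with probability at least $1-\eta$:
\begin{itemize}
\item no one-signed path of diameter at least $w$ stays within $\eps$ of $\partial D$;
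\item no one-signed path of diameter at least $\eps/4$, starting at distance at least $\eps$ from $\partial D$, has $|\phi_n|\ge M-a$ throughout.
\end{itemize}
Let $\xi_0$ be smooth, equal to $\pm1$ on $N_\pm$, nonnegative off $U_-$ and nonpositive off $U_+$. Let $\chi=1$ on $K$ and at distance at least $\eps/2$ from $\partial D$. By the Beurling estimate, we can take $\{\chi=1\}$ so large that $\pm b_n\ge0$ on $N_\pm\cap\{\chi<1\}$ for large $n$. Put $\xi=M\chi\xi_0$. Part~1 is then clear. Also, $\pm(a+f_n)\ge0$ on $N_\pm$, and $\pm(a+f_n)\ge M-a$ on $N_\pm\cap\{\chi=1\}$.

Suppose that $\gamma^f_n$ meets $K_+$. The vertices along its $-$ side then contain a path in $N_+$ of diameter at least $w$. This path lies in $V_n$, since the boundary vertices in $N_+$ are on the $+$ side. On it we have $\phi_n<-(a+f_n)\le0$. By the first property above, the path has a vertex at distance more than $\eps$ from $\partial D$. A subpath starting at that vertex contradicts the second property.

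So $\gamma_n^f$ avoids $K_+$. Each point of $K_+\cap D_n$ is joined within $K_+\cap D_n$ to the positive boundary arc, and hence lies on the $+$ side. The same argument applies to $K_-$.\epf

\pf{Lemma~\ref{tight}}
By Lemma~\ref{arm}, outside an event of arbitrarily small probability, every arc in question has a piece of fixed positive diameter in a fixed compact subset of $D$. That piece joins two opposite sides of a rectangle from a fixed finite family of small axis-parallel rectangles. It is therefore enough to bound the number of disjoint left-right crossings of one rectangle $R_1$. We choose coordinates so that $R_j=[0,1]\times[-jL,jL]$, and we may assume that $R_3\subset D$.

Apply Lemma~\ref{steer}, with $\eta$ small, to
\[
K_-=[0,\tfrac18]\times[-3L,3L],\qquad K_+=[\tfrac14,1]\times[-3L,3L].
\]
Reveal $\gamma^f_n$, and stop if the tilt fails. Otherwise $\gamma_n^f$ crosses $R_3$ vertically between $K_-$ and $K_+$. So $S^f_n$ contains a simple lattice path $\pi$ crossing $R_2$ from bottom to top, which we choose by a fixed rule. Let $\Omega$ be the part of $R_2$ to the right of $\pi$.

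Reveal the signs of $h_n$ on $\pi$. Then go up $\pi$, and at each sign change follow the contour into $\Omega$ until it leaves $\Omega$. At every stage this is a balanced exploration. Let $\alpha_1,\alpha_2,\dots$ be the arcs that leave through the right side of $R_2$. Each left-right crossing of $R_1$ ends with one of them.

Let $\sigma_k$ be the sign just above $\alpha_k$. A contour that leaves $\pi$ between $\alpha_k$ and $\alpha_{k+1}$ must return to $\pi$ between them. So the number of sign changes there is even, and $\sigma_{k+1}=-\sigma_k$.

Let $\mathcal G_k$ be generated by the answers obtained up to the completion of $\alpha_k$, or up to the end if there is no $\alpha_k$. For each vertex $v$, Lemma~\ref{moments} shows that
\[
m_k(v)=\E[h_n(v)\mid\mathcal G_k]
\]
is a martingale bounded by $C$. As a function of $v$, it is harmonic off the revealed set.

Take a vertical line through lattice vertices, within one mesh of abscissa $1/2$. Let $y_k$ be the height of the highest point of $\alpha_k$ on this line. The sequence $y_k$ is increasing. For small $\rho>0$, let $v_j$ be the vertex of the line nearest to height $j\rho$. Suppose that
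\begin{equation}\label{bin}
|y_k|\le L,\qquad (j-2)\rho\le y_k<(j-1)\rho .
\end{equation}
Then $v_j$ lies above $\alpha_k$ and within $3\rho$ of it. With $r=\min(1/8,L/2)$, the disc $B(v_j,r)$ lies in $\Omega$ and misses $S^f_n$. The only vertices of this disc above $\alpha_k$ that are revealed at stage $k$ are those along $\alpha_k$, and they belong to $S_{\sigma_k}$. Lemma~\ref{moments} and the Beurling estimate give
\[
\sigma_k\,m_k(v_j)\ge c-C(\rho/r)^\beta\ge c/2
\]
for a suitable $\rho$ independent of $n$.

For fixed $j$, the indices $k$ satisfying~(\ref{bin}) are consecutive. Their number is thus at most two plus twice the number of upcrossings of $[-c/2,c/2]$ by $m_k(v_j)$. By Doob's upcrossing inequality it has bounded mean. Summing over the boundedly many $j$ completes the proof.\epf

\pf{Lemma~\ref{compare}}
Given $\mathcal F_S$, the variable $\Lambda^S(v)$ is centered Gaussian. For $v\in B(z,6r)$ its variance is
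\[
G_{V_n\setminus S}(v,v)-G_{B_0\setminus S}(v,v)\le G_{V_n}(v,v)-G_{B_0}(v,v)\le C .
\]
The first inequality holds because both sides count closed walks from $v$ that leave $B_0$, and those on the left must also avoid $S$.

The function $\Lambda^S$ vanishes on $S$ and is harmonic on $B_0\setminus S$, so $|\Lambda^S|$ is subharmonic in $B_0$. By the mean value inequality, its maximum over $B(z,3r)$ has bounded second moment. The Beurling estimate gives the claim.\epf

\pf{Theorem~\ref{bulk}}
Fix the marked points. We begin with a covering statement.

\smallskip\noindent{\it Claim. Let $Q\subset D$ be a closed disc or a closed sector of an annulus, and let $J_+,J_-$ be disjoint closed arcs of $\partial Q$. Consider one or two arcs $\alpha^i$ of limit loops, with disjoint time intervals if they belong to the same loop. Suppose that each has one endpoint in $J_+$ and one in $J_-$, and otherwise lies in the interior of $Q$. Let $t_i$ be an interior time of $\alpha^i$. Then there is a tilt in $\mathcal T$ such that, for each $i$ and large $n$, the approximating arc $\alpha^i_n$ restricted to a fixed neighborhood of $t_i$ is a subarc of $\gamma^f_n$, and $f_n=0$ near it. If there are two arcs, then $\alpha^1(t_1)\ne\alpha^2(t_2)$.}
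\smallskip

Parametrize each arc by $[0,1]$, starting in $J_+$, and take $s>0$ with all $[t_i-s,t_i+s]\subset(0,1)$. Join $J_+$ to $\partial_+$ and $J_-$ to $\partial_-$ by disjoint paths outside $Q$. Thin neighborhoods of the two resulting sets form an admissible pair such that $\alpha^i[0,t_i+s]$ avoids $\overline{U_-}$ and $\alpha^i[t_i-s,1]$ avoids $\overline{U_+}$. Take the $j$th tilt for this pair, with $j$ so large that it succeeds for large $n$ and that $K^j_\pm$ and $K^j$ contain neighborhoods of $J_\pm$ and $Q$.

Let $e$ be an edge crossed by $\alpha^i_n[t_i-s,t_i+s]$. The positive vertices along $\alpha^i_n[0,t_i+s]$ join the positive endpoint of $e$ to $K^j_+$. On them $h_n>0$ and $f_n\ge0$, so this path does not cross $\gamma^f_n$. The positive endpoint of $e$ is therefore on the $+$ side. Using $\alpha^i_n[t_i-s,1]$ in the same way, we see that the negative endpoint is on the $-$ side. So $\gamma^f_n$ crosses $e$. Also $f_n=0$ near $e$, by part~1 of Lemma~\ref{steer}.

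With two arcs we obtain two disjoint subarcs of $\gamma^f_n$. The part of $\gamma^f_n$ between $\alpha^1_n(t_1)$ and $\alpha^2_n(t_2)$ contains half of each, so its diameter is bounded below. Since the limit of $\gamma^f_n$ is simple, $\alpha^1(t_1)\neq\alpha^2(t_2)$. This proves the claim.

Now suppose that $p\in D$ is visited twice. Following the loops forward and backward from the two visits gives four strands. For small $r$, they all reach distance $2r$ from $p$ during nonoverlapping time intervals, and $\overline{B(p,2r)}\subset D$. A real function has only countably many local maximum values. So we can choose $r$ that is not such a value for the distance to $p$ along any strand. Let $q_1,\dots,q_4$ be the points where the strands first reach $\partial B(p,r)$.

These points are distinct. Suppose that two strands share the point $q$. Each is inside $B(p,r)$ before its hitting time, and is outside $\overline{B(p,r)}$ at times arbitrarily soon afterwards. Take $\eta$ small, and then $\eta'$ smaller still. Each of the two hitting times is then an interior time of a crossing, from the inner arc to the outer arc, of
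\[
Q=\{z:\ r-\eta\le|z-p|\le r+\eta',\ |\arg((z-p)/(q-p))|\le1\}.
\]
This contradicts the claim.

Whatever the cyclic order of $q_1,\dots,q_4$, there are two disjoint arcs $J_\pm$ of $\partial B(p,r)$, each containing one point from each visit. The claim with $Q=\overline{B(p,r)}$ now gives a contradiction. So no point of $D$ is visited twice.

Finally, let $p\in\ell\cap D$. The two strands from $p$ leave a small disc at distinct points. By the claim, a piece of $\ell_n$ around the time of the visit is a subarc of some $\gamma^f_n$, with $f_n=0$ nearby. Both $\ell$ and the limit of $\gamma^f_n$ visit $p$ only once. So the remaining parts of $\ell_n$ and $\gamma^f_n$ avoid a fixed disc around $p$.\epf

\pf{Theorem~\ref{boundary}}
We first show that a contour cannot approach $\partial D$ with its negative side facing the boundary.

\smallskip\noindent{\it Claim. Let $B$ be a rational disc. Let $I\subset B$ be a proper closed arc of $\partial D$ with endpoints in $\mathcal P$, and let $x$ be an interior point of $I$. There is no subsequence of contour arcs $\alpha_n$, each a crosscut of $B$, such that $\dist(x,\alpha_n)\to0$ and $I_n$ lies in the component of $B\setminus\alpha_n$ on the negative side of $\alpha_n$.}
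\smallskip

Suppose that such arcs exist. Along a further subsequence they converge to an arc of a limit loop $\ell$. At some interior time, this arc passes through a point $p\in D\cap B$. Apply Theorem~\ref{bulk} with marked points outside $I$. We get a tilt in $\mathcal T$ and a rational disc $B'\ni p$ such that $\gamma^f_n\cap B'=\alpha_n\cap B'$ for large $n$ in the subsequence.

Consider the following balanced exploration. Reveal $\gamma^f_n$ and take the first edge that it crosses in $B'$, if there is one. If $h_n$ changes sign across that edge, follow the contour in both directions until it leaves $B$. In our situation this finds $\alpha_n$. Put
\[
X_n=\mu_{I_n,S}(S_-),\qquad Y_n=\mu_{I_n,S}(S\setminus S_-).
\]
There are countably many choices of $B$, $I$, $B'$ and the tilt, and we include all the pairs $(X_n,Y_n)$ among the variables of Section~\ref{thms}. By Lemma~\ref{expo}, almost surely no choice has $\lim X_n=\infty$ and $\lim Y_n<\infty$.

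The set $S\setminus S_-$ consists of vertices along $\gamma^f_n$ and positive vertices along $\alpha_n$. The former stay at a positive distance from $I$. An excursion from $I_n$ whose first visit to $S$ is at one of the latter must have come within $2\delta_n$ of $\partial B$, because $I_n$ is on the negative side of $\alpha_n$. So $Y_n$ is bounded along the subsequence, by~(\ref{flux}).

By the Beurling estimate, there is a small $r>0$ such that $u_{I_n}\ge1/2$ on $V_n\cap B(x,r)$ for large $n$. Let $Z_n$ be the set of vertices along $\alpha_n$ in this disc. Consider the concentric lattice hexagons around a boundary vertex nearest to $x_n$. For some $\eps_n\to0$, all those of radius $k\delta_n\in[\eps_n,r/2]$ meet both $Z_n$ and $\partial_n$. They are disjoint and have $6k$ edges, so $\capa(Z_n)\ge c\sum_k1/k\to\infty$. By~(\ref{flux}), $X_n+Y_n\ge\capa(Z_n)/2\to\infty$. This contradiction proves the claim.

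Suppose that a limit loop $\ell$ of generation two passes through $x\in\partial D$. Choose a rational disc $B\ni x$ whose closure does not contain $\ell$, and an arc $I$ as in the claim. The segment from $x_n$ to the nearest point of $\ell_n$ reaches $\ell_n$ from outside, which is its negative side. The crosscut of $B$ in $\ell_n$ through that point contradicts the claim. Loops of higher generation are surrounded by loops of generation two, so they also avoid $\partial D$.

Now suppose that the second assertion fails. Along a subsequence, the endpoints of $c_n$ converge to a point $x$ that $\ell$ visits twice. By Theorem~\ref{bulk}, $x\in\partial D$. So $\ell$ has generation one and its inner side is negative. Choose $B\ni x$ so small that both arcs of $\ell_n$ leave $\overline B$, and choose $I$ as before.

The endpoints of $c_n$ lie on two different crosscuts of $B$ contained in $\ell_n$. Since $c_n$ joins their negative sides, the components of $B$ on their positive sides are disjoint. The arc $I_n$ is connected and meets neither crosscut. It therefore lies on the negative side of at least one of them, contradicting the claim.\epf

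\pf{Theorem~\ref{layers}}
As in the metric graph case~\cite{ALS2}, we verify the properties in (F1). Let $k\ge1$. Each vertex of $S^k_n\cap W^k_n$ has sign $(-1)^k$ and has a neighbor of the opposite sign. All vertices adjacent to $W^k_n$ from outside have the opposite sign. So $H^k_n$ has sign $(-1)^k$ on $W^k_n$, and Lemma~\ref{moments} gives
\begin{equation}\label{l2}
\E[H^k_n(v)^2\mid\K]\le C\qquad\text{for }v\in W^k_n,
\end{equation}
where $\K$ is the outcome of the exploration of $S^k_n$.

\smallskip\noindent{\it Step 1: holes.} Let $O$ be a hole of $\tilde A^k$ and let $z\in O$. For large $n$, a fixed neighborhood of $z$ is surrounded by a contour of generation $k$. Winding numbers around $z$ converge, so this contour is $\ell_n=\ell^j_n$ for a fixed $j$. Its limit $\ell$ is contained in $\tilde A^k$. Inside $\ell_n$, the set $S^k_n$ consists exactly of the vertices along $\ell_n$. Hence $O$ is the component of $\mathbb C\setminus\ell$ containing $z$.

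\smallskip\noindent{\it Step 2: boundary values.} Let $p\in\partial O\cap D$. Take the tilt and the disc $B$ given by Theorem~\ref{bulk}. Take a rational disc $B_0=B(z_0,8r)$ with closure in $B\cap D$ and $p\in B(z_0,r)$.

The sets $S^k_n$ and $S^f_n$ have the same vertices in $B_0$ inside $\ell_n$, and a walk in $B_0$ cannot leave the interior of $\ell_n$ without visiting them. So the function $H^{S\cup(V_n\setminus B_0)}h_n$ is the same in that region for $S=S^k_n$ and for $S=S^f_n$. That is,
\[
H^k_n=H^{S^f_n}(h_n+f_n)-H^{S^f_n}f_n+\Lambda^{S^f_n}-\Lambda^{S^k_n}
\]
at the vertices of $B_0$ inside $\ell_n$.

Let $z\in O$ be close to $p$. The segment from $z$ to the nearest point of $\ell_n$ stays in $B$ and arrives on the side with sign $(-1)^k$. So $z$ lies on that side of $\gamma^f_n$, and the first term on the right tends to $(-1)^k\lambda$ by Lemma~\ref{tilted}. In the limit, the other three terms are at most a finite random constant times $|z-p|^\beta$. For the second term this is the Beurling estimate, since $f_n$ is bounded and vanishes on $B$. For the last two it is Lemma~\ref{compare}. We conclude that $H^k(z)\to(-1)^k\lambda$ as $z\to p$ in $O$.

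If $k\ge2$, then $\partial O\subset D$ by Theorem~\ref{boundary}, and the maximum principle gives $H^k=(-1)^k\lambda$ in $O$.

Let $k=1$. A fixed point of $\partial D$ almost surely lies on no limit loop. By Fubini's theorem, $\partial O\cap\partial D$ has zero harmonic measure in $D$, and hence in $O$. Let $\psi:\mathbb D\to O$ be a conformal map chosen as a function of $\tilde A^1$. Then $H^1\circ\psi$ has radial limit $-\lambda$ almost everywhere.

By~(\ref{l2}) and Fatou's lemma, $\E[H^1(z)^2\mid\tilde A^1]\le C$ for $z\in D\setminus\tilde A^1$. The means of $(H^1\circ\psi)^2$ over centered circles increase with the radius and have bounded conditional expectation. They are thus almost surely bounded. So $H^1\circ\psi$ is the Poisson integral of its radial limits, and $H^1=-\lambda$ in $O$.

\smallskip\noindent{\it Step 3: positivity.} For $k\ge0$, let $g^k_n=H^k_n1_{W^k_n}$. Let $\nu^k_n$ be the measure with density $|h_n|$ on the hexagons of interior vertices of generation $k$. Then
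\begin{equation}\label{increment}
H^{k+1}_n-H^k_n=(-1)^k\nu^k_n+g^{k+1}_n-g^k_n .
\end{equation}
By~(\ref{l2}), the $L^2(D)$ norms of $g^k_n$ have bounded second moments. We include these norms and the distributions $g^k_n$ among the variables of Section~\ref{thms}. Then $g^k_n$ converges weakly in $L^2(D)$ to some $g^k$, which equals $H^k$ off $\tilde A^k$. By~(\ref{increment}), $\nu^k_n$ converges weakly to a finite positive measure $\nu^k$, and
\begin{equation}\label{signed}
H^{k+1}=(-1)^k\nu^k+g^{k+1}\qquad\text{in }D\setminus\tilde A^k .
\end{equation}

We next show that $\tilde A^{k+1}\setminus\tilde A^k$ has zero area. Average the fields against a smooth bump of radius $\rho$ around $z$, and let $\rho\to0$. By~(\ref{signed}) and Lebesgue's differentiation theorem, the averages of $H^{k+1}$ stay bounded for almost every $z\in D\setminus\tilde A^k$. If $z\in\tilde A^{k+1}$, the averages of $h-H^{k+1}$ have bounded conditional variance, because $\tilde A^{k+1}$ connects $z$ to $\partial D$. But the averages of $h$ are Gaussian with variance tending to infinity. Hence $\Prob(z\in\tilde A^{k+1}\setminus\tilde A^k)=0$ for almost every $z$.

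By induction, each $\tilde A^k\cap D$ has zero area. Step~2 then gives $g^{k+1}=(-1)^{k+1}\lambda$ almost everywhere, and~(\ref{signed}) becomes
\begin{equation}\label{positive}
(-1)^kH^{k+1}+\lambda=\nu^k\ge0\qquad\text{in }D\setminus\tilde A^k .
\end{equation}

\smallskip\noindent{\it Step 4: identification.} By (L), $\tilde A^1$ is a connected local set of $\Phi$ with $\Phi_{\tilde A^1}=H^1-a$. Step~2, (\ref{positive}) and (F1) show that $\tilde A^1=\A_{-a-\lambda}(\Phi)$.

For $k\ge1$, condition on $(\tilde A^k,H^k)$ and fix a hole $O$. The field $(-1)^kh-\lambda$ is a zero-boundary GFF in $O$. Since $S^k_n$ and $H^k_n$ are $\mathcal F_{S^{k+1}_n}$-measurable, (L) shows that $\tilde A^{k+1}\cap\overline O$ is a local set of this field. It contains $\partial O$, and it is connected because $\tilde A^{k+1}$ and $\partial O$ are. Its associated distribution is $(-1)^kH^{k+1}-\lambda=\nu^k-2\lambda$, which equals $-2\lambda$ off the set. By (F1) the set is $C_O$. The theorem follows by induction.\epf

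\pf{Theorems~\ref{exist} and~\ref{identify}}
We work in a subsequential limit as in Section~\ref{thms}. Let $\ell$ be a limit loop of generation $k$. Take $p\in\ell\cap D$ and the tilt given by Theorem~\ref{bulk}. The limit of $\gamma^f_n$ is a simple crosscut of $D$, so there are points $z$ arbitrarily close to $p$ on its side of sign $(-1)^k$. For large $n$, such a point is inside $\ell_n$ and at a distance from it that is bounded below. By Step~1 above and Theorem~\ref{layers}, the component $O$ of $\mathbb C\setminus\ell$ containing $z$ is a hole of $A^k$.

Let $\psi_n$ map $\mathbb D$ conformally onto the interior of $\ell_n$, with $\psi_n(0)=z$ and $\psi_n'(0)>0$. Let $\zeta\in\partial\mathbb D$ and let $\rho$ be small. By Wolff's lemma~\cite[Proposition~2.2]{Po}, some circular crosscut centered at $\zeta$, of radius between $\rho$ and $\sqrt\rho$, has an image of length at most $C|\log\rho|^{-1/2}$.

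By Theorem~\ref{boundary}, one of the two parts into which this image cuts the interior of $\ell_n$ has small diameter, uniformly in $\zeta$ and in large $n$. That part cannot contain $z$, so it is the image of the part near $\zeta$. Thus the maps $\psi_n$ are equicontinuous on $\overline{\mathbb D}$. By Carath\'eodory's kernel theorem they converge, now uniformly, to the conformal map onto $O$. Hence $\ell$ is the boundary curve of $O$.

Conversely, Step~1 shows that every hole of $A^k$ arises in this way. It arises from only one index $j$, because contours of the same generation have disjoint interiors. Since $\ell_n^j$ converges for each $j$ and the limiting diameters tend to zero, $\Gamma^a_n\to\Gamma^a$.

The cluster bounded by $\ell_n$ is contained in the part of $S^{k+1}_n$ inside $\ell_n$, and is within $\delta_n$ of all of it. So it converges to $A^{k+1}\cap\overline O=C_O$. Its measure is the restriction of $\nu^k_n$ to the interior of $\ell_n$. This converges weakly to $\nu^k|_O$ provided that $\nu^k(A^k)=0$.

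To check this, let $N$ be the $\rho$-neighborhood of $S^k_n\cup\partial_n$. The left side of~(\ref{increment}) has zero conditional mean given $\mathcal F_{S^k_n}$. Therefore, by~(\ref{l2}),
\[
\E\,\nu^k_n(N)\le\E\int_N(|g^k_n|+|g^{k+1}_n|)\le C\big(\E\,\mathrm{area}(N\cap D)\big)^{1/2}.
\]
Let $n\to\infty$ and then $\rho\to0$. Since $A^k\cap D$ has zero area, $\nu^k(A^k)=0$. By Step~4 and (F2), $\nu^k|_O$ is the Minkowski content measure of $C_O$.

We have shown that every subsequential limit of the loops, clusters and measures is the same measurable function of the limiting field. So they converge in law jointly with $\phi_n$. Since $\phi_n\to\Phi$ in probability, they converge in probability.\epf

\pf{Theorem~\ref{features}}
Part~1 follows from Lemma~\ref{tight} and Theorems~\ref{bulk} and~\ref{boundary}. Part~2 follows from Theorem~\ref{identify} and (F1), since a conformal map between Jordan domains extends to a homeomorphism of the closures. For part~3, apply (F2) successively in the holes containing $z$. The hitting time of $-b$ is distributed as $b^2/Z^2$, and $2\pi(2\lambda)^2=\pi^2$.\epf

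\pf{Corollary~\ref{conj}}
Take $a=0$. The negative clusters of $\phi_n$ are exactly its clusters of odd generation. By Theorem~\ref{identify}, they converge to the sets $C_O$, where $O$ runs over the holes of odd generation. By (F4) with $b=\lambda$, these are exactly the holes labeled $-\lambda$ in the recursion. Apply the same argument to $-\phi_n$ for the positive clusters. Both convergences are in probability, so they hold jointly.\epf

\pf{Corollary~\ref{cle}}
Put $b=a+\lambda$, and pass to a subsequence along which the convergence is almost sure. The contours of generation one at heights $-a$ and $a$ converge to the hole boundaries of $\A_{-b}(\Phi)$ and $\A_{-b}(-\Phi)$. By (F4), each hole in either family is a hole of $\A_{-b,b}$, or is strictly contained in a hole of $\A_{-b,b}$ that belongs to the other family. A hole of $\A_{-b,b}$ belongs to only one family, and is contained in no hole of the other.

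Two discrete contours at the two heights bound disjoint clusters, so their interiors are nested or disjoint. If the limiting holes meet, the discrete interiors are eventually nested, and an inclusion of interiors passes to the limit. So a macroscopic contour is eventually outermost exactly when its limit bounds a hole of $\A_{-b,b}$. The case $a=\lambda$ follows from (F3).\epf

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman, A.~Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} {\bf 99} (1999).
\bibitem{ALS1} J.~Aru, T.~Lupu, A.~Sep\'ulveda, First passage sets of the 2D continuum Gaussian free field, \emph{Probab. Theory Related Fields} {\bf 176} (2020).
\bibitem{ALS2} J.~Aru, T.~Lupu, A.~Sep\'ulveda, The first passage sets of the 2D Gaussian free field: convergence and isomorphisms, \emph{Comm. Math. Phys.} {\bf 375} (2020).
\bibitem{ALS3} J.~Aru, T.~Lupu, A.~Sep\'ulveda, Excursion decomposition of the 2D continuum GFF, arXiv:2304.03150.
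\bibitem{ASW} J.~Aru, A.~Sep\'ulveda, W.~Werner, On bounded-type thin local sets of the two-dimensional Gaussian free field, \emph{J. Inst. Math. Jussieu} {\bf 18} (2019).
\bibitem{BH} S.~Benoist, C.~Hongler, The scaling limit of critical Ising interfaces is $CLE_3$, \emph{Ann. Probab.} {\bf 47} (2019).
\bibitem{BGL} Y.~Bi, Y.~Gao, X.~Li, One-arm probabilities for the two-dimensional metric-graph and discrete Gaussian free field, arXiv:2603.25400.
\bibitem{CN} F.~Camia, C.~M.~Newman, Two-dimensional critical percolation: the full scaling limit, \emph{Comm. Math. Phys.} {\bf 268} (2006).
\bibitem{CS} D.~Chelkak, S.~Smirnov, Discrete complex analysis on isoradial graphs, \emph{Adv. Math.} {\bf 228} (2011).
\bibitem{DL} J.~Ding, L.~Li, Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups, \emph{Comm. Math. Phys.} {\bf 360} (2018).
\bibitem{DWW} J.~Ding, M.~Wirth, H.~Wu, Crossing estimates from metric graph and discrete GFF, arXiv:2001.06447.
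\bibitem{DLQ} H.~Duminil-Copin, M.~Lis, W.~Qian, Conformal invariance of double random currents I: identification of the limit, arXiv:2107.12985.
\bibitem{FX} X.~Fang, Y.~Xu, Tightness of bulk crossing heights for the planar discrete Gaussian free field, arXiv:2611.20051.
\bibitem{KS} A.~Kemppainen, S.~Smirnov, Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE, arXiv:1609.08527.
\bibitem{KH} J.~Kondev, C.~L.~Henley, Geometrical exponents of contour loops on random Gaussian surfaces, \emph{Phys. Rev. Lett.} {\bf 74} (1995).
\bibitem{LL} G.~F.~Lawler, V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{Lu1} T.~Lupu, From loop clusters and random interlacements to the free field, \emph{Ann. Probab.} {\bf 44} (2016).
\bibitem{Lu2} T.~Lupu, Convergence of the two-dimensional random walk loop-soup clusters to CLE, \emph{J. Eur. Math. Soc.} {\bf 21} (2019).
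\bibitem{MS} J.~Miller, S.~Sheffield, Imaginary geometry I: interacting SLEs, \emph{Probab. Theory Related Fields} {\bf 164} (2016).
\bibitem{OA1} OpenAI, The curve scaling limit of half-plane double dimers, preprint (2026), github.com/openai/math.
\bibitem{OA2} OpenAI, The joint scaling limit of critical Ashkin--Teller currents, preprint (2026), github.com/openai/math.
\bibitem{Po} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{SS1} O.~Schramm, S.~Sheffield, Contour lines of the two-dimensional discrete Gaussian free field, \emph{Acta Math.} {\bf 202} (2009).
\bibitem{SS2} O.~Schramm, S.~Sheffield, A contour line of the continuum Gaussian free field, \emph{Probab. Theory Related Fields} {\bf 157} (2013).
\end{thebibliography}

\end{document}
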